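# Bi-Lipschitz equisingular Nash approximation of analytic maps and sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** The theorems of Lempert, Coste–Ruiz–Shiota and Bilski approximate an analytic solution of Nash equations by Nash solutions. We show that the approximation can also preserve the zero sets and the sizes of finitely many prescribed Nash expressions, up to a global homeomorphism that is arbitrarily Lipschitz-close to the identity. Consequently, every real or complex analytic set germ is ambient bi-Lipschitz equivalent to an algebraic germ. Also, every relatively compact open subset of a reduced Stein space is bi-Lipschitz homeomorphic to an open subset of an affine algebraic set. In contrast, an analytic function germ need not be bi-Lipschitz right equivalent to a Nash germ.

## 1. Introduction

Let $\mathbb K=\mathbb R$ or $\mathbb C$. Throughout, $K\subset\mathbb K^n$ is compact, and it is polynomially convex if $\mathbb K=\mathbb C$. A *Nash* function is an analytic function that is locally algebraic over the polynomials. We write $\|\varphi\|_{\rm Lip}=\sup|\varphi|+\operatorname{Lip}\varphi$.

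### Known results

*Approximation.* Let $Q$ be Nash, and let $f$ be analytic near $K$ with $Q(x,f(x))=0$. Then $f$ is a uniform limit of Nash solutions, by Lempert [L] over $\mathbb C$ and by Coste–Ruiz–Shiota [CRS] on compact real Nash manifolds. Bilski [B] gave a geometric proof of a semi-global version, and Bilski–Parusiński [BP] gave one of Lempert's full theorem. Adamus–Bilski [AB] approximated pure-dimensional analytic sets in Runge domains by Nash sets, in the sense of holomorphic chains. These statements do not control the topology of singularities.

*Local algebraicity.* Mostowski [M1] proved that every analytic set germ is ambient homeomorphic to an algebraic germ. Bilski–Parusiński–Rond [BPR] proved the analogue for function germs. The homeomorphism for sets can be chosen subanalytic, arc-analytic and tangent to the identity to any order [BKPR]. A homeomorphic Nash model with the same Hilbert–Samuel function also exists [AP].

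These results are local, and they do not give bi-Lipschitz maps. Parusiński's survey [P2] raises the bi-Lipschitz problem, asking in particular whether every analytic function germ is bi-Lipschitz equivalent to a Nash or polynomial germ. Valette [V] gives semialgebraic bi-Lipschitz models of subanalytic sets, but those models need not be analytic sets.

*Global algebraicity.* Relatively compact domains in Stein spaces are biholomorphic to domains in affine varieties when the space is smooth [S, DLS] or has isolated singularities [L]. This fails for general singularities [W1].

### New results

**Theorem A.** Let $f$ be an analytic map from a neighbourhood of $K$ to $\mathbb K^k$. Let $Q_1,\dots,Q_r$ be Nash functions near the graph of $f|_K$. There are open sets $K\subset U\Subset U'\subset\mathbb K^n$ with the following property.

For every $\varepsilon>0$, every finite $E\subset K$ and every $m\ge1$, there are a Nash map $\tilde f:U'\to\mathbb K^k$ and a compactly supported bi-Lipschitz homeomorphism $h$ of $\mathbb K^n$, with $h(U)\subset U'$, such that:

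- **(a)** $|\tilde f-f|<\varepsilon$ on $U'$, and $\|h-\mathrm{id}\|_{\rm Lip}<\varepsilon$.
- **(b)** For all $x\in U$ and all $j$,
$$\big|Q_j\big(h(x),\tilde f(h(x))\big)-Q_j(x,f(x))\big|\le\varepsilon\,|Q_j(x,f(x))|.$$
- **(c)** $\tilde f-f$ and $h-\mathrm{id}$ are $O(|x-a|^m)$ at each $a\in E$.

When $Q_j(x,f(x))\equiv0$, (b) says that $\tilde f$ solves the same equation. This recovers the approximation theorem of [B] in its global form. For the other $j$, and $\varepsilon<1$, (b) says that $h$ carries the old zero set onto the new one.

Lempert's theorem for a map between singular affine varieties is also included. Extend the map to an ambient neighbourhood, and take as the $Q_j$ the equations of both the source and the target.

**Corollary B.**

1. Let $X_1,\dots,X_l$ be zero sets of analytic maps defined near $K$. There is a neighbourhood $U$ of $K$ such that, for every $\varepsilon>0$, some homeomorphism $h$ of $\mathbb K^n$ with $\|h-\mathrm{id}\|_{\rm Lip}<\varepsilon$ maps every $X_i\cap U$ onto a Nash subset of $h(U)$.
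2. Every analytic set germ in $(\mathbb K^n,0)$ is mapped onto an algebraic germ by a bi-Lipschitz homeomorphism germ $h$ of $(\mathbb K^n,0)$. For given $\varepsilon$ and $m$, one can require $\operatorname{Lip}(h-\mathrm{id})<\varepsilon$ and $h(x)=x+O(|x|^m)$.
3. Every relatively compact open subset of a reduced Stein space is bi-Lipschitz homeomorphic to an open subset of a complex affine algebraic set. Distances are those induced by holomorphic embeddings.

**Theorem C.** Let $f$ be an analytic function near $K$. There are open sets $K\subset U\Subset U'$ such that, for every $\varepsilon>0$, there are a Nash function $\tilde f$ on $U'$ and an open topological embedding $h:U\to U'$ with
$$\tilde f\circ h=f,\qquad |\tilde f-f|<\varepsilon,\qquad |h-\mathrm{id}|<\varepsilon .$$

**Theorem D (sharpness).**

1. There is an analytic germ $f:(\mathbb K^3,0)\to(\mathbb K,0)$ that is not of the form $g\circ h$, with $g$ Nash and $h$ a bi-Lipschitz homeomorphism germ.
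2. In Theorem A, $h$ cannot in general be $C^1$.

Part 1 answers the question of [P2] negatively for right equivalence. Part 2 is Whitney's classical example.

To my knowledge, Theorem A and Corollary B(1), (3) are new even with "homeomorphism" in place of "bi-Lipschitz homeomorphism". The Lipschitz conclusion is new even for germs. We do not claim that $h$ is subanalytic or arc-analytic, as it is in [BKPR].

### Method

We factor $f$ through a map into a smooth algebraic variety, transverse to a family of Lipschitz vector fields that preserve the relevant zero sets. Every small perturbation of this map is then equisingular.

The main step is Proposition 5. It combines a Néron-type blow-up with the absorption of high-order terms familiar from finite determinacy (Tougeron, Mather, Kuo). The language of non-characteristic maps is borrowed from microlocal analysis.

## 2. Results used

**(P) Popescu's theorem [Po].** Let $R$ be a regular Noetherian algebra over a field of characteristic zero. The inclusion of any finitely generated subalgebra $B\subset R$ factors as $B\to A\to R$, with $A$ smooth and of finite type over the field.

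**(M) Mostowski's theorem** ([M2], in the form of [P1, Prop. 1.5]; see also [PP, §2.2]). Every complex analytic set germ has a bounded representative $X$ with a filtration by complex analytic sets
$$X=X^d\supset\dots\supset X^0\supset X^{-1}=\emptyset$$
and a constant $C$ with the following properties. Each stratum $X^i\setminus X^{i-1}$ is empty or smooth of pure dimension $i$. Call a vector field *stratified* if it is tangent to the strata. If $X^{i-1}\subset W\subset X^i$, then every stratified field $v$ on $W$ with $\|v\|_{\rm Lip}<\infty$ extends to a stratified field on $X^i$ with Lipschitz constant at most $C\|v\|_{\rm Lip}$.

**(W) Whitney stratifications [W2].** Every finite constructible partition of a smooth complex variety has a finite refinement into smooth locally closed subvarieties whose conormal bundles have closed union.

*Definable* means globally subanalytic [DM]. Definable functions of one variable are polynomially bounded. Łojasiewicz's inequality states that if $\varphi,\psi$ are continuous and definable on a compact set and $\psi^{-1}(0)\subset\varphi^{-1}(0)$, then $|\varphi|^e\le C|\psi|$ for some $e,C$.

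We use repeatedly that the Zariski and Euclidean closures of a complex constructible set agree. The letter $C$ denotes varying positive constants.

## 3. The characteristic variety

In Sections 3 and 4, $Y$ is a smooth complex affine variety, possibly disconnected, equipped with regular functions $P=(P_1,\dots,P_r)$. Morphisms between such varieties must respect these tuples. Metric notions refer to a closed embedding $Y\subset\mathbb C^\nu$.

A **tame field** on a definable open set $W\subset Y$ is a definable, locally Lipschitz section $\eta$ of $TY|_W$ such that, locally on $W$,
$$|dP_j(\eta)|\le C|P_j|\qquad(1\le j\le r).\tag{3.1}$$
It need not be holomorphic.

**Lemma 1.** After multiplication by a suitable positive function, a tame field on $W$ extends by zero to a tame field on $Y$.

*Proof.* Put $\delta(y)=\min\{\operatorname{dist}(y,Y\setminus W),(1+|y|)^{-1}\}$. On the compact set $\{\delta\ge t\}$, both $\|\eta\|_{\rm Lip}$ and the best constant in (3.1) are finite. They are definable in $t$, so they are at most $Ct^{-L}$ for some $L$ and all $0<t\le1$. Then $\delta^{L+1}\eta$, extended by zero, is Lipschitz and satisfies (3.1). ∎

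For a finite family $\mathcal F$ of tame fields on $Y$, let $\operatorname{Ann}\mathcal F\subset T^*Y$ be the set of complex covectors annihilating them. Enlarging $\mathcal F$ shrinks this set. By Noetherianity, the Zariski closures of the sets $\operatorname{Ann}\mathcal F$ have a smallest member
$$\Lambda_Y\subset T^*Y .$$
It is a closed algebraic cone. We say that $\mathcal F$ *computes* $\Lambda_Y$ if it attains this minimum. By Lemma 1, $\Lambda_{Y^\circ}=\Lambda_Y|_{Y^\circ}$ for every affine Zariski open set $Y^\circ\subset Y$.

A linear map $\ell$ into $T_yY$ is **non-characteristic** if $\lambda\circ\ell\ne0$ for every nonzero $\lambda\in\Lambda_{Y,y}$. This is a Zariski open condition on $(y,\ell)$, because $\mathbb P\Lambda_Y\to Y$ is proper. It implies that the image of $\ell$ and the values of a computing family span $T_yY$.

**Lemma 2.** Let $p:Y'\to Y$ be a morphism with $dp_{y'}$ non-characteristic. Then
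$$\Lambda_{Y',y'}\subset dp_{y'}^*\,\Lambda_{Y,p(y')}.$$
In particular, for any morphism $p$, if $dp\circ\ell$ is non-characteristic, then so is $\ell$.

*Proof.* Shrink $Y'$ so that $dp$ is non-characteristic everywhere. Let $\mathcal F=(\eta_1,\dots,\eta_l)$ compute $\Lambda_Y$. The bundle map
$$TY'\oplus\mathbb C^l\to p^*TY,\qquad (v,a)\mapsto dp(v)-\sum a_i\,\eta_i\circ p$$
is surjective, definable and locally Lipschitz. Hence the orthogonal projection onto its kernel is definable and locally Lipschitz.

Apply this projection to finitely many regular generating sections, and keep the $TY'$-components. The resulting fields satisfy (3.1) and span $dp^{-1}(\operatorname{span}\mathcal F)$ at each point. Their annihilator is therefore $dp^*\operatorname{Ann}\mathcal F\subset dp^*\Lambda_Y$.

The set $dp^*\Lambda_Y$ is Zariski closed, since $dp^*$ induces a proper morphism $Y'\times_Y\mathbb P\Lambda_Y\to\mathbb PT^*Y'$. This proves the inclusion. For the last assertion, note that $dp$ is non-characteristic whenever $dp\circ\ell$ is. ∎

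We next extract definable fields from (M), following Mostowski's projection construction.

**Lemma 3.** Let $G_1,\dots,G_a$ be nonzero complex polynomials vanishing at $0$. Stratify the germ $X=\{\prod G_l=0\}$ as in (M). There are an open ball $B$ about $0$ and finitely many definable Lipschitz fields on the ambient space, vanishing outside $B$, such that:

- their flows preserve each set $\{G_l=0\}$;
- their values at each point of $X\cap B$ span the tangent space of its stratum.

*Proof.* Put $d_i=\min(1,\operatorname{dist}(\cdot,X^i))$, with $d_i=1$ if $X^i$ is empty. Let $\Pi_z$ be the orthogonal projection onto the tangent space of the stratum through $z$. Apply (M) to a field that is zero on $X^{i-1}$ and is a unit tangent vector at $z$. This gives
$$\|\Pi_z-\Pi_{z'}\|\le C|z-z'|/d_{i-1}(z)\qquad(z,z'\in X^i\setminus X^{i-1}).\tag{3.2}$$

Suppose an ambient Lipschitz field $v$ is stratified on $X^{i-1}$. We claim that $\Pi v$ is Lipschitz on $X^i$. Let $w$ be a stratified Lipschitz extension of $v|_{X^{i-1}}$ to $X^i$. Then $\Pi v=w+\Pi(v-w)$ and $|v-w|\le Cd_{i-1}$, so (3.2) proves the claim.

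Choose $B$ so small that the $X^i$ and $d_i$ are definable on $\overline B$. Let $\chi$ be the distance to the complement of $B$. For each $i$ and each basis vector $\mathbf e$, start with $v=\chi d_{i-1}\mathbf e$. Extend $\Pi v$ from $X^i\cap\overline B$ to the ambient space by McShane's formula, which is definable, and multiply by $\chi$. Repeat this operation for $i+1,i+2,\dots$.

The resulting fields are definable, Lipschitz and stratified. On $(X^i\setminus X^{i-1})\cap B$, those started at level $i$ are positive multiples of the vectors $\Pi_z\mathbf e$, so they span the tangent space.

By uniqueness of trajectories, the flows preserve the closed sets $X^i$, and hence the connected components of the strata. They therefore preserve the irreducible components of $X$, and so each $\{G_l=0\}$. ∎

**Lemma 4.** Every closed algebraic subset $D\subset Y$ has a finite partition into smooth locally closed subvarieties $S$ such that $\Lambda_{Y,y}$ annihilates $T_yS$ for all $y\in S$.

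*Proof.* Let $S\subset Y$ be closed and irreducible. We first find finitely many tame fields spanning $TS$ on a dense Zariski open subset of $S$.

Embed $Y\subsetneq\mathbb C^\nu$ so that the $P_j$ are coordinates. Let $\hat Y,\hat S\subset\mathbb C^{1+\nu}$ be the cones over the projective closures, and put $d=\dim\hat S$. Apply Lemma 3 to the coordinates $z_0,\dots,z_\nu$ together with homogeneous equations of $\hat Y$ and $\hat S$.

The resulting fields $v$ are tangent to the coordinate hyperplanes, and to $\hat Y$ and $\hat S$ at their smooth points. At a point of $(\hat S_{\rm reg}\cap B)\setminus X^{d-1}$ they span a space of dimension at least $d$, hence all of $T\hat S$.

The tangent cone $\Gamma$ of $X^{d-1}$ at $0$ is algebraic of dimension less than $d$. So the Zariski open set $W=\{y\in\mathbb C^\nu:(1,y)\notin\Gamma\}$ meets $S$. Put
$$Z=\{(y,t):t>0,\ t(1,y)\notin B\setminus X^{d-1}\},\qquad \tau(y)=\tfrac12\operatorname{dist}((y,0),Z).$$
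The function $\tau$ is definable and Lipschitz. It is positive on $W$, by the definition of $\Gamma$. Thus $z(y)=\tau(y)(1,y)$ lies in $B\setminus X^{d-1}$ for $y\in W$.

With $\varpi(z_0,z')=z'/z_0$, define
$$\eta(y)=d\varpi_{z(y)}\big(v(z(y))\big),\qquad y\in W.$$
These fields are definable, locally Lipschitz and tangent to $Y$. They span $TS$ on $S_{\rm reg}\cap W$. The $j$-th component of $\eta$ vanishes on $\{y_j=0\}$, so it is locally $O(|y_j|)$. Hence the fields are tame on $Y\cap W$, and Lemma 1 extends them to $Y$.

Noetherian induction now gives a finite partition of $Y$ into smooth locally closed subvarieties, and a finite family $\mathcal F$, such that $\operatorname{Ann}\mathcal F$ lies in the union of the conormal bundles. Refine the partition by (W), compatibly with $D$. The union of the conormal bundles can only grow, and it becomes Zariski closed. It therefore contains $\Lambda_Y$. ∎

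## 4. Non-characteristic models

Let $R$ be a regular Noetherian $\mathbb C$-algebra with $\mathbb C$-derivations $\partial_1,\dots,\partial_n$. Assume the Jacobian condition:

**(J)** For every prime $\mathfrak p$ and every regular system of parameters $g_1,\dots,g_c$ of $R_\mathfrak p$, the matrix $(\partial_ig_j)$ has rank $c$ over the residue field.

Fix $q\in R^r$, and let $O$ be $R$ or a localization of $R$. A **model** over $O$ is a pair $(Y,P)$ as in Section 3, together with a $\mathbb C$-morphism $s:\operatorname{Spec}O\to Y$ such that $s^*P=q$.

The derivations $\partial_i\circ s^*$ define a morphism $ds:\operatorname{Spec}O\to\operatorname{Hom}(\mathbb C^n,TY)$. The model is **non-characteristic at a prime** if $ds$ sends that prime into the open subscheme of non-characteristic maps. Such primes form an open set.

An inclusion of constructible sets that holds on complex points holds on all scheme points. Lemma 2 therefore gives:

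**(Mon)** If $s=p\circ s'$ for a morphism $p$ of models, and $s$ is non-characteristic at a prime, then so is $s'$.

**Proposition 5.** Let $O=R_\mathfrak p$, with maximal ideal $\mathfrak m$. Suppose that a model $(Y_0,s_0)$ over $O$ is non-characteristic at every prime other than $\mathfrak m$. Then some model over $O$ is non-characteristic at $\mathfrak m$.

*Proof.* Let $\kappa=O/\mathfrak m$, and let $g=(g_1,\dots,g_c)$ be a regular system of parameters. The case $c=0$ is allowed, with empty tuples. All varieties constructed below carry the pullback of $P$.

**Step 1: choice of exponents.** Shrink $Y_0$ around $s_0(\mathfrak m)$ so that it has étale coordinates $y$. In these coordinates, tangent vectors are columns and covectors $\lambda$ are rows. Let $F(y,\lambda)$ be a tuple of generators of the ideal of $\Lambda_{Y_0}$, homogeneous in $\lambda$. Consider
$$I=\big(F(s_0,\lambda),\ \lambda\,\partial_1(s_0^*y),\dots,\lambda\,\partial_n(s_0^*y)\big)\subset O[\lambda].$$
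By hypothesis, every prime containing $I$ contains $\mathfrak m$ or contains all the $\lambda_j$. So for some $L\ge1$,
$$(g_i\lambda_j)^L\in I\quad\text{for all }i,j.\tag{4.1}$$

Let $\eta_1,\dots,\eta_l$ compute $\Lambda_{Y_0}$. There is a single integer $e\ge1$ such that, locally on $Y_0$,
$$|F(y,\lambda)|^e\le C\max_i|\lambda\,\eta_i(y)|\qquad(|\lambda|=1).\tag{4.2}$$
To see this, truncate both $|F|$ and $\max_i|\lambda\eta_i|$ at $1$. Multiply them by a positive continuous semialgebraic function that tends to zero at infinity on $Y_0$. Then apply Łojasiewicz's inequality on the one-point compactification of $Y_0\times\{|\lambda|=1\}$.

Fix $N=4Le+2$.

**Step 2: adapted coordinates.** By Cohen's structure theorem, $O/\mathfrak m^N\cong\kappa[g]/(g)^N$ as $\mathbb C$-algebras. Choose finitely many generators of $\mathbb C[Y_0]$. Let $a=(a_1,\dots,a_d)$ list all the coefficients in $\kappa$ of their images, and put $\kappa_1=\mathbb C(a)$.

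Let $A=\mathbb C[Y_0][\gamma_1,\dots,\gamma_c,\alpha_1,\dots,\alpha_d]$. Extend $s_0^*$ to $s_1^*:A\to O$ by sending $\gamma_i$ to $g_i$, and $\alpha_i$ to a lift of $a_i\in O/\mathfrak m^N$. Let $\mathfrak q$ be the preimage of $\mathfrak m$. The image of $A_\mathfrak q$ in $O/\mathfrak m^N$ is exactly $\kappa_1[g]/(g)^N$.

The maximal ideal of $A_\mathfrak q$ is therefore generated by $\gamma$ and the kernel of $A_\mathfrak q\to O/\mathfrak m^N$. The $\gamma_i$ are independent modulo the square of this maximal ideal, because the $g_i$ are independent modulo $\mathfrak m^2$. So $A_\mathfrak q$ has a regular system of parameters $(\gamma,w)$ with
$$s_1^*w_i\in\mathfrak m^N.\tag{4.3}$$
The induced surjection
$$A_\mathfrak q\big/\big((\gamma)^{N-1}+(w)\big)\longrightarrow\kappa_1[g]/(g)^{N-1}\tag{4.4}$$
is an isomorphism, since the two rings have the same length.

Let $t$ lift a transcendence basis of $\kappa_1/\mathbb C$. Choose an affine neighbourhood $Y_1$ of $\mathfrak q$ in $\operatorname{Spec}A$ such that:

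- $(t,\gamma,w)$ are étale coordinates on $Y_1$;
- $M=\{\gamma=w=0\}$ is irreducible with generic point $\mathfrak q$.

Write $u=(t,\gamma)$. Let $p:Y_1\to Y_0$ be the projection, which is a submersion.

**Step 3: an inequality on $Y_1$.** Let $I'\subset A_\mathfrak q[\lambda]$ be generated by the entries of $F(p,\lambda)$ and $\lambda\,\partial_up$. By (4.3), $\partial_i(s_1^*w_j)\in\mathfrak m^{N-1}$. The chain rule for $s_0=p\circ s_1$ then gives
$$I\subset I'O[\lambda]+\mathfrak m^{N-1}O[\lambda].$$
The extension $\kappa_1[g,\lambda]/(g)^{N-1}\subset\kappa[g,\lambda]/(g)^{N-1}$ is faithfully flat. So (4.1) and (4.4) imply
$$(\gamma_i\lambda_j)^L\in I'+(\gamma)^{N-1}+(w).$$
Shrink $Y_1$ around $\mathfrak q$ to clear the denominators in these relations. Then, locally on $Y_1$ and for $|\lambda|=1$,
$$|\gamma|^L\le C\big(|F(p,\lambda)|+|\lambda\,\partial_up|+|\gamma|^{N-1}+|w|\big).\tag{4.5}$$

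**Step 4: the new model.** Introduce variables $b=(b_{i\beta})$, indexed by the $w_i$ and by the multi-indices $\beta$ with $|\beta|=N$. They range over an affine space $\mathbb A$. Put
$$Y_2=\Big\{w_i=\sum_{|\beta|=N}b_{i\beta}\gamma^\beta\ \text{ for all }i\Big\}\subset Y_1\times\mathbb A .$$
This variety is smooth, with étale coordinates $(u,b)$. By (4.3), $s_1$ lifts to $s_2:\operatorname{Spec}O\to Y_2$. Let $\Psi:Y_2\to Y_0$ be the projection, and put
$$D=\{\gamma=0\}=M\times\mathbb A\subset Y_2.$$
The map $\Psi$ is a submersion off $D$.

The entries of $\partial_b\Psi$ lie in $(\gamma)^N$. Near each point of $D$ we also have $w=O(|\gamma|^N)$ and $\partial_u\Psi=\partial_up+O(|\gamma|^{N-1})$. Since $N-1>L$, the error terms in (4.5) can be absorbed. Thus, near **every** point of $D$,
$$|\gamma|^L\le C\big(|F(\Psi,\lambda)|+|\lambda\,\partial_u\Psi|\big)\qquad(|\lambda|=1).\tag{4.6}$$

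**Step 5: over $D$, the cone $\Lambda_{Y_2}$ annihilates the $b$-directions.** Consider the locally Lipschitz definable matrix
$$H=(\partial_u\Psi,\ \eta_1\circ\Psi,\dots,\eta_l\circ\Psi).$$
By (4.2) and (4.6), $|\gamma|^{Le}\le C|\lambda H|$ for unit $\lambda$, near each point of $D$. Hence $W=D\cup\{H\text{ is surjective}\}$ is definable and open. Near each point of $D$, and off $D$,
$$\|(HH^*)^{-1}\|\le C|\gamma|^{-2Le}.$$

For each coordinate $b'$ among the $b_{i\beta}$, define on $W\setminus D$
$$(\xi,\zeta)=-H^*(HH^*)^{-1}\,\partial_{b'}\Psi .$$
Here $\xi$ is a vector in the $u$-directions and $\zeta\in\mathbb C^l$. Near a point of $D$, this map is $O(|\gamma|^{N-2Le})$. Its pointwise Lipschitz constant is $O(|\gamma|^{N-1-4Le})$, which is bounded. A segment in a coordinate ball either lies in $D$ or meets $D$ at most once. So the extension by zero across $D$ is locally Lipschitz.

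The field $\theta=\partial/\partial b'+\xi$ satisfies $d\Psi(\theta)=-\sum\zeta_i\,\eta_i\circ\Psi$. It is therefore tame on $W$, and it equals $\partial/\partial b'$ on $D$.

Using Lemma 1, add these fields to a family $\mathcal F$ computing $\Lambda_{Y_2}$. The Zariski closure of $(\operatorname{Ann}\mathcal F)|_D$ then annihilates the $b$-directions.

It remains to treat the Zariski closure of $\Lambda_{Y_2}|_{Y_2\setminus D}$, which equals its Euclidean closure. By Lemma 2, a covector $\omega\in\Lambda_{Y_2}$ over $Y_2\setminus D$ has the form $\lambda\circ d\Psi$ with $F(\Psi,\lambda)=0$. Near a point of $D$, (4.6) gives $|\gamma|^L|\lambda|\le C|\omega|$. Hence
$$|\omega(\partial/\partial b')|\le C|\gamma|^N|\lambda|\le C|\gamma|^{N-L}|\omega|.$$
So every limit of such covectors over $D$ annihilates $\partial/\partial b'$.

**Step 6: conclusion.** Partition $D$ as in Lemma 4. By generic smoothness, there is a dense Zariski open set $M^\circ\subset M$ such that every piece $S$ maps submersively to $M$ at all its points over $M^\circ$.

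At such a point, $TS$ and the $b$-directions together span $TD$. By Lemma 4 and Step 5, at every point of $M^\circ\times\mathbb A$,
$$\Lambda_{Y_2}\subset\operatorname{span}(d\gamma_1,\dots,d\gamma_c).$$
So a linear map $\ell$ based at such a point is non-characteristic whenever $d\gamma\circ\ell$ has rank $c$.

The point $s_2(\mathfrak m)$ lies over the generic point of $M$, hence in $M^\circ\times\mathbb A$. Finally, $d\gamma\circ ds_2=(\partial_ig_j)$ has rank $c$ at $\mathfrak m$, by (J). Thus $(Y_2,s_2)$ is non-characteristic at $\mathfrak m$. ∎

Let $B\subset R$ be a finitely generated subalgebra containing the $q_j$. A smooth factorization $B\to A\to R$ of the inclusion defines a model $\operatorname{Spec}A$, with $P$ the image of $q$ in $A$.

**Theorem 6.** There is a finitely generated subalgebra $B_0\subset R$, containing the $q_j$, with the following property. For every finitely generated $B\supset B_0$, every smooth factorization $B\to A\to R$ gives a model that is non-characteristic at all primes.

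*Proof.* Models over $R$ exist by (P). Given two models, apply (P) to the subalgebra of $R$ generated by their images. By (Mon), the new model is non-characteristic wherever either of the two is. So the non-characteristic loci of models form a directed family of open subsets of the Noetherian space $\operatorname{Spec}R$. This family has a largest member $\mathcal U$.

Suppose $\mathcal U\ne\operatorname{Spec}R$, and choose a prime $\mathfrak p$ minimal in the complement. Proposition 5 gives a model $(Y_2,s_2)$ over $R_\mathfrak p$ that is non-characteristic at the closed point.

The ring $R_\mathfrak p$ is the filtered colimit of the rings $B[1/\varphi]$, with $B\subset R$ finitely generated and $\varphi\in B\setminus\mathfrak p$. So $s_2^*$ factors through one of them, with $P$ mapping to $q\in B^r$. Take a smooth factorization $B\to A\to R$. It gives a morphism $\operatorname{Spec}A[1/\varphi]\to Y_2$ of models over $R_\mathfrak p$. By (Mon), the model $\operatorname{Spec}A$ is non-characteristic at $\mathfrak p$, a contradiction.

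Thus some model is non-characteristic everywhere. Let $B_0$ be the image of its coordinate ring in $R$, and apply (Mon) once more. ∎

## 5. Proof of Theorem A

We need two standard facts.

**Lemma 7.** Let $K'\subset\mathbb C^n$ be a compact polynomial polyhedron. The ring $R=\mathcal O(K')$ of holomorphic germs along $K'$ is regular and Noetherian. It satisfies (J) for $\partial_i=\partial/\partial x_i$.

*Proof.* Noetherianity is Frisch's theorem for semianalytic Stein compact sets [F]. By Cartan's theorems, the maximal ideals correspond to the points $x\in K'$, and $R_{\mathfrak m_x}\to\mathcal O_x$ induces an isomorphism of completions. So $R$ is regular and $R\to\mathcal O_x$ is flat.

Let $\mathfrak p=(\varphi_1,\dots,\varphi_a)$ be a prime of height $c$, with zero set $T$. By Cartan's theorems and the Nullstellensatz, the $\varphi_i$ generate the reduced ideal sheaf of $T$ near $K'$.

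Choose $x\in T\cap K'$. By going-down, each component of the germ $T_x$ has codimension at least $c$. So the Jacobian of $\varphi$ has rank at least $c$ at the smooth points of $T$ near $x$. Hence some $c\times c$ minor does not belong to $\mathfrak p$. Writing the $\varphi_i$ in terms of parameters of $R_\mathfrak p$ gives (J). ∎

**Lemma 8 (Artin–Mazur [AM]).** Let $Q$ be a Nash map on an open set $\Omega\subset\mathbb C^d$ with finitely many components. There is an open holomorphic embedding $\sigma$ of $\Omega$ into an affine variety $V$ such that the coordinates and the components of $Q$ are pullbacks of regular functions.

*Proof.* Taking disjoint unions, we may assume that $\Omega$ is connected. Let $\mathbb C[V]$ be the normalization of the $d$-dimensional domain $\mathbb C[z,Q]$. Its elements are locally bounded meromorphic functions on $\Omega$, hence holomorphic. This defines $\sigma$.

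The map $\sigma$ has the left inverse $z$, so it is an embedding. Its image is open because $V$ has dimension $d$ and, being normal, is locally analytically irreducible. ∎

### The model

Choose a compact polynomial polyhedron $K'\subset\mathbb C^n$ with $K$ in its interior. Take it so small that $f$ is holomorphic near $K'$, and $Q$ is holomorphic and Nash on a neighbourhood $\Omega$ of the graph over $K'$. We may assume that $\Omega$ has finitely many components. In the real case we complexify the data and take $K'$ invariant under conjugation. This is possible because compact subsets of $\mathbb R^n$ are polynomially convex.

Put $R=\mathcal O(K')$ and $q_j=Q_j(x,f(x))$. With $V,\sigma$ from Lemma 8, the map $x\mapsto\sigma(x,f(x))$ gives a homomorphism $\mathbb C[V]\to R$. Choose a finitely generated $B\subset R$ containing its image and the algebra $B_0$ of Theorem 6. Apply (P).

We obtain a smooth affine variety $Y\subset\mathbb C^\nu$ and a holomorphic map $s$ from a neighbourhood of $K'$ to $Y$, with $ds$ non-characteristic on $K'$. We also obtain a regular map $\pi:Y\to V\to\mathbb C^{n+k}$ such that
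$$\pi\circ s=(\mathrm{id},f),\qquad P_j=Q_j\circ\pi\ \text{ near }s(K').\tag{5.1}$$
The second identity holds on the preimage of the open set $\sigma(\Omega)$. Let $\eta_1,\dots,\eta_l$ compute $\Lambda_Y$. Together with $ds$, these fields span $TY$ along $s$ over $K'$.

In the real case, write $R=R_{\mathbb R}\otimes_{\mathbb R}\mathbb C$, where $R_{\mathbb R}$ consists of the germs commuting with conjugation. This ring is regular and Noetherian, by faithfully flat descent. Take $B=B_{\mathbb R}\otimes\mathbb C$ and apply (P) over $\mathbb R$. Then $Y,P,\pi,s$ are real. The real and imaginary parts of the $\eta_i$ along $Y(\mathbb R)$ satisfy (3.1) and have the same spanning property over $\mathbb R$.

From now on we work with $\mathbb K$-points.

### The deformation

There is a Nash retraction $\rho$ from a neighbourhood of $s(K'\cap\mathbb K^n)$ in $\mathbb K^\nu$ into $Y$, as in [DLS]. To construct it, choose an algebraic complement to $TY$ in $Y\times\mathbb K^\nu$, and invert $(y,v)\mapsto y+v$ near the relevant compact part of the zero section.

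Fix open sets $K\subset U\Subset U'\Subset U''\Subset\mathbb K^n\cap\operatorname{int}K'$. Fix a smooth cutoff $\chi$, supported in $U''$ and equal to $1$ near $\overline{U'}$.

By the Oka–Weil theorem and Hermite interpolation, there is a polynomial map $\tilde s$ over $\mathbb K$ that has the same $m$-jets as $s$ on $E$, with $\delta=\sup_{K'}|\tilde s-s|$ arbitrarily small. All constants below are independent of $\tilde s$. Put
$$s_t=\rho\big(s+t(\tilde s-s)\big),\qquad0\le t\le1.$$
Then $s_0=s$, and $s_1$ is Nash. By Cauchy's estimates, $s_t-s$ and $\partial_ts_t$ are $O(\delta)$ in $C^2$ near $\overline{U''}$.

For small $\delta$, the linear maps
$$H_t=(ds_t,\ \eta_1\circ s_t,\dots,\eta_l\circ s_t):\mathbb K^{n+l}\to T_{s_t(x)}Y$$
are uniformly surjective and uniformly Lipschitz in $x\in\overline{U''}$. Let $(\xi_t,a_t)$ be the solution of least norm of
$$\partial_ts_t+ds_t(\xi_t)=-\sum_ia_{t,i}\,\eta_i\circ s_t.\tag{5.2}$$
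It is continuous in $t$, and $\|(\xi_t,a_t)\|_{\rm Lip}\le C\delta$. The flow $\phi_t$ of $\chi\xi_t$ therefore satisfies $\|\phi_t-\mathrm{id}\|_{\rm Lip}\le C\delta$.

For $x\in U$, the trajectory $\phi_t(x)$ stays in $U'$. Put $z_j(t)=P_j(s_t(\phi_t(x)))$. By (5.2) and (3.1), $|z_j'|\le C\delta|z_j|$. Gronwall's inequality gives
$$|P_j(s_1(\phi_1(x)))-q_j(x)|\le(e^{C\delta}-1)\,|q_j(x)|.\tag{5.3}$$

Write $\pi\circ s_1=(\alpha,\beta)$. These Nash maps are $O(\delta)$-close to $(\mathrm{id},f)$ in $C^1$. Hence $\hat\alpha=\mathrm{id}+\chi\cdot(\alpha-\mathrm{id})$ is a diffeomorphism of $\mathbb K^n$, and its inverse is Nash on $U'$. Set
$$\tilde f=\beta\circ\hat\alpha^{-1}|_{U'},\qquad h=\hat\alpha\circ\phi_1.$$
For small $\delta$, we have $h(U)\subset U'$, and (a) holds. For $x\in U$,
$$(h(x),\tilde f(h(x)))=\pi(s_1(\phi_1(x))).$$
So (5.1) and (5.3) give (b).

At $a\in E$, the maps $s_t-s$ and $\partial_ts_t$ are $O(|x-a|^m)$. The same then holds for $\xi_t$, $\phi_1-\mathrm{id}$, $\alpha-\mathrm{id}$ and $\beta-f$. This gives (c). ∎

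## 6. Sets and functions

**Proof of Corollary B.**

(1) Let $f$ list the defining functions of all the $X_i$. Apply Theorem A with $Q_j(x,y)=y_j$ and $\varepsilon<1$.

(2) Do the same with $K=E=\{0\}$ and $m\ge2$. This maps the analytic germ onto a Nash germ. By [BKPR, Prop. 4.1], every Nash germ is mapped onto an algebraic germ by a Nash diffeomorphism of the form $x+O(|x|^m)$. Compose the two maps and shrink the neighbourhood.

(3) Let $D$ be the given open set. Its closure has a relatively compact Stein neighbourhood $X$. Since $X$ has bounded embedding dimension, the Stein embedding theorem realizes it as a closed analytic subset of some $\mathbb C^n$.

Let $K$ be a closed ball containing $\overline D$. Near $K$, the set $X$ is defined by finitely many holomorphic functions. Apply the proof of (1), shrinking $U$ to a ball. Then $h(X\cap U)$ is the zero set of a Nash map $\tilde f$ on the connected open set $h(U)$.

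Apply Lemma 8 to $\tilde f$. The embedding $\sigma$ identifies this zero set with an open subset of an affine algebraic set, and $\sigma$ is bi-Lipschitz on compact sets. The required map is $\sigma\circ h|_D$. ∎

**Proof of Theorem C.** Choose $K'$ as in Section 5. Let $\{c_1,\dots,c_r\}$ be a nonempty finite set containing the critical values of $f$ on $K'\cap\mathbb K^n$. Carry out Section 5 with $Q_j(x,y)=y-c_j$.

Let $G$ be the last component of $\pi$. Put $f_t=G\circ s_t$ and $\mu(y)=\min_j|y-c_j|$. By (3.1), $|dG(\eta_i)|\le C\mu(G)$. So (5.2) shows that
$$e_t:=\partial_tf_t+df_t(\xi_t)\quad\text{satisfies}\quad|e_t|\le C\delta\,\mu(f_t).$$

We claim that, for some $0<\vartheta<1$ and all small $\delta$,
$$\mu(f_t)^\vartheta\le C|df_t|\quad\text{on }\overline{U''}.\tag{6.1}$$
Łojasiewicz's gradient inequality gives $\mu(G)^\vartheta\le C|dG|$ near $s(\overline{U''})$, wherever $\mu(G)$ is small. Uniform surjectivity of $H_t$ gives
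$$|dG|\circ s_t\le C(|df_t|+\mu(f_t)).$$
Together these prove (6.1) where $\mu(f_t)\le\mu_0$, for a fixed small $\mu_0>0$. Elsewhere $\mu(f)\ge\mu_0/2$. There $|df|$ is bounded below, and hence so is $|df_t|$. This proves the claim.

Where $\mu(f_t)\neq0$, let $\zeta_t$ be the solution of least norm of $df_t(\zeta_t)=-e_t$. It is locally Lipschitz there. By (6.1), $|\zeta_t|\le C\delta\,\mu(f_t)^{1-\vartheta}$.

If $x\in U$ and $\mu(f(x))\ne0$, let $\psi_t(x)$ be the trajectory of $\xi_t+\zeta_t$ starting at $x$. Along it, $f_t$ is constant and the speed is $O(\delta)$, so it exists for $0\le t\le1$. If $\mu(f(x))=0$, put $\psi_t(x)=\phi_t(x)$. In both cases $f_1(\psi_1(x))=f(x)$, using (5.3) in the second case.

Gronwall's inequality gives
$$|\psi_1(x)-\phi_1(x)|\le C\delta\,\mu(f(x))^{1-\vartheta}.$$
So $\psi_1$ is continuous, including at the points where $\mu(f)=0$.

If $\psi_1(x)=\psi_1(x')$, then $f(x)=f(x')$. Both trajectories therefore follow the same locally Lipschitz field, and $x=x'$. By invariance of domain, $\psi_1$ is an open embedding. Take $\tilde f=f_1$ and $h=\psi_1$. ∎

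## 7. Proof of Theorem D

**Part 1.** We let the polar invariants of Henry–Parusiński [HP] vary transcendentally along a line.

The quartic $\varphi_0(t)=(t^2-1)^2+1$ has nondegenerate critical points $-1,0,1$, with critical values $1,2,1$. The map sending $(a,b,c)$ to the critical values of $\varphi_0+at^2+bt+c$ has an invertible Vandermonde Jacobian at $0$. So there is an analytic family of monic quartics $\varphi_z$, with critical points $t_i(z)$ and critical values
$$(c_1,c_2,c_3)(z)=(1,\ 2+z,\ e^z).$$
Define the analytic germ
$$f(x,y,z)=y^8\varphi_z(x/y^2).$$

For a $C^1$ function $g$ and a compact set $L$, consider sequences of triples $p,p',p''\in L$ such that:

- at all three points, $0\neq g\to0$ and $|dg|=o(|g|^{3/4})$;
- the mutual distances of the points are $o(|g(p)|^{1/8})$.

Let $\Sigma(g,L)\subset\mathbb K^2$ be the set of limits of $\big(g(p')/g(p),\,g(p'')/g(p)\big)$ along such sequences.

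Suppose $f=g\circ h$, with $g$ Nash and $h$ bi-Lipschitz. Let $L$ be a small closed ball about $h(0)$. The norm of a differential is the pointwise Lipschitz constant, so $|df|$ and $|dg|\circ h$ are comparable. Therefore
$$\Sigma:=\Sigma(f,h^{-1}(L))=\Sigma(g,L).$$
The set on the right is semialgebraic, by the Tarski–Seidenberg theorem.

*An upper bound for $\Sigma$.* Put $\varrho=\max(|x|,|y|^2)$. Then
$$|f|\le C\varrho^4,\qquad \partial_xf=4\prod_i\big(x-t_i(z)y^2\big).$$
The gradient condition gives $\partial_xf=o(\varrho^3)$. After passing to a subsequence, $x/y^2-t_i(z)\to0$ for some $i$. Then $f=y^8(c_i(z)+o(1))$, and so $y\to0$.

The distance condition now forces the ratios of the three $y$-coordinates to tend to $1$, and the differences of the $z$-coordinates to tend to $0$. Hence $\Sigma$ lies in the finite union of the analytic curves $z\mapsto(c_j/c_i,\,c_k/c_i)(z)$.

*A lower bound for $\Sigma$.* Fix a small $z$ and let $y\to0$. At the three points $(t_i(z)y^2,y,z)$ we have $f=c_i(z)y^8$ and $|df|=O(|y|^7)$. Their mutual distances are $O(|y|^2)$. So $(2+z,e^z)\in\Sigma$.

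By the upper bound, the image of $\Sigma$ under $(w_1,w_2)\mapsto(w_1,|w_2|)$ has measure zero in $\mathbb K\times\mathbb R$. Being semialgebraic, it lies in a real algebraic hypersurface. By the lower bound, it contains $(2+z,e^{\operatorname{Re}z})$ for all small $z$. This contradicts the transcendence of the exponential function.

**Part 2** (after [W1]). Take $K=\{0\}\subset\mathbb K^3$, $Q_j(x,y)=y_j$, and
$$f=\big(x_1,\ x_2,\ x_2-x_1,\ x_2-(3+x_3)x_1,\ x_2-(4+e^{x_3})x_1\big).$$
Suppose that $h$ is $C^1$ and $\varepsilon$ is small. By (b), the sets $\{\tilde f_j=0\}$ are five smooth, pairwise transverse Nash surfaces. They meet along a Nash curve, the image of the $x_3$-axis. The cross-ratios of their tangent planes are Nash functions on this curve, so any two of them are algebraically dependent.

The $\mathbb K$-linear part of $dh$ is invertible and maps the old tangent planes to the new ones. It therefore preserves their cross-ratios. This makes $3+x_3$ and $4+e^{x_3}$ algebraically dependent, a contradiction. ∎
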